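\documentclass[preprint,10pt]{elsarticle}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MGL}{\mathrm{MGL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\begin{frontmatter}

\title{The Possible Values of the $u^n$-invariants of a Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u^n(F)$ be the supremum of the dimensions of the anisotropic quadratic forms in $I_q^n F$. We determine the values of this invariant for all $n \geq 2$, in every characteristic, including $2$. A positive integer occurs if and only if it equals $2^{n+1}-2^i$ for some $1 \leq i \leq n$, or is even and at least $2^{n+1}$. We also show that nonzero values can be prescribed for $u^2,\dots,u^m$ simultaneously, subject only to $u^2 \geq \dots \geq u^m$. In particular, for every $n \geq 3$ there is a field of characteristic $2$ with $sl_2^n(F)=1$ and $sl_2^{n-1}(F)=\infty$.
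\end{abstract}

\end{frontmatter}

\section{Introduction}

The Witt group of even-dimensional nonsingular quadratic forms over a field $F$ is filtered by the subgroups $I_q^n F$. Chapman and McKinnie \cite{CM} attached to this filtration the invariants
$$u^n(F)=\sup\{\dim \varphi : \varphi \in I_q^n F \text{ is anisotropic}\},$$
which satisfy $u^1(F) \geq u^2(F) \geq \cdots$. When $\operatorname{char}(F)=2$, the first of these is the $u$-invariant $u(F)$, and $I_q^n F/I_q^{n+1}F$ is the Kato-Milne group $H_2^n(F)$ by \cite{Kato}. In \cite{CM} the symbol length $sl_2^n(F)$ of this group is bounded in terms of $u^2(F),\dots,u^n(F)$, and it is shown that $sl_2^n(F)=1$ leaves only two possible values for $u^n(F)$. This raises the analogue of Kaplansky's problem on the $u$-invariant: which values do the $u^n$ take in general, and how do they constrain one another?

For $n=2$, every even number from $4$ on occurs, by Merkurjev \cite{Merkurjev} and, in characteristic $2$, by Mammone, Tignol and Wadsworth \cite{MTW}. These proofs rest on the Schur index of the Clifford algebra, which gives no information about forms in $I_q^3 F$. For general $n$, Karpenko's theorem \cite{Holes} shows that a finite nonzero value of $u^n$ lies in
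$$D_n=\{2^{n+1}-2^i : 1 \leq i \leq n\} \cup \{d \in 2\ZZ : d \geq 2^{n+1}\}.$$
Vishik constructed anisotropic forms in $I_q^n$ of all these dimensions in characteristic $0$ (see \cite{Holes}). The difficulty is to keep such a form anisotropic while making all the larger ones isotropic.

We prove that for any $d_2 \geq d_3 \geq \dots \geq d_m$ with $d_n \in D_n \cup \{\infty\}$, every field has an extension $F$ with $u^n(F)=d_n$ for $2 \leq n \leq m$ (Theorem \ref{Main}). In particular, the set of values of $u^n$ is exactly $D_n \cup \{0,\infty\}$ in each characteristic. The fields are towers of function fields of quadrics, as in \cite{Merkurjev}. The Schur index is replaced by an ideal that measures which cobordism classes on a quadric are defined over the base field.

\section{Preliminaries}

We follow \cite{EKM} for quadratic forms. The characteristic is arbitrary, and a ``form'' is a nonsingular quadratic form of even dimension. We write $\HH$ for the hyperbolic plane, $\varphi_{an}$ for the anisotropic part of $\varphi$, and $F(\psi)$ for the function field of the projective quadric of a form $\psi$ with $\dim \psi \geq 4$. The $1$-fold Pfister forms are the forms $[1,a]=x^2+xy+ay^2$ with $1-4a \neq 0$. The $n$-fold Pfister forms are the forms $\pi \perp b\pi$, where $\pi$ is an $(n-1)$-fold Pfister form and $b \in F^\times$. Their scalar multiples generate $I_q^n F$, and $\varphi \in I_q^n F$ means that the Witt class of $\varphi$ lies in this group.

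\begin{thm}[{\cite{Holes}}]\label{Holes}
The dimension of a nonzero anisotropic form in $I_q^n F$ belongs to $D_n$. In particular, it is at least $2^n$.
\end{thm}

In \cite{Holes} the characteristic is not $2$. If it is $2$, take a complete discrete valuation ring of characteristic $0$ with residue field $F$. Forms and isometries lift to this ring, so an anisotropic form in $I_q^n F$ lifts to an anisotropic form of the same dimension in $I_q^n$ of the fraction field.

Let $\LL$ be the Lazard ring, graded in nonpositive degrees. An $\LL$-algebra $A$ is a commutative ring with a formal group law $x \oplus y$. We put
$$[2](t)=t \oplus t, \qquad R_A=A[[t]]/([2](t)),$$
and we note that
\begin{equation}\label{Theta}
x \oplus y=y+x\,\Theta(x,y), \qquad \text{where } \Theta \equiv 1 \pmod y.
\end{equation}
We say that $A$ has ``height $N$'' ($N \geq 1$) if it is a complete noetherian local ring, with maximal ideal $\mm_A$, and the series $[2](t)$ modulo $\mm_A$ vanishes to order exactly $2^N$. In this case $R_A$ is free over $A$ with basis $1,t,\dots,t^{2^N-1}$, by Weierstrass preparation. For any elements $v_1,v_2,\dots$ of a $\ZZ_{(2)}$-algebra there is a formal group law with
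$$[2](t)=2t \oplus v_1t^2 \oplus v_2t^4 \oplus \cdots$$
(Araki's generators, \cite[Appendix A2.2]{Ravenel}).

We need a version of algebraic cobordism in which the characteristic of the base field is not inverted. We obtain it by specialization from characteristic $0$, a device used for Steenrod operations in \cite{FS}, \cite{Primozic} and \cite{AE}. In characteristic $0$ one may use the theory of \cite{LM} instead.

\begin{prop}\label{Cobordism}
Let $k$ be a prime field. There is a contravariant functor $\Omega$ to graded $\LL$-algebras, defined on the regular schemes that are quasi-projective over some field containing $k$, with the following properties.
\begin{enumerate}
\item For every field $F \supseteq k$, it is an oriented cohomology theory on smooth $F$-varieties in the sense of \cite[Definition 1.1.2]{LM}, with $\Omega(\Spec F)=\LL$ and the universal formal group law. Push-forwards commute with extensions of $F$.
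\item A closed immersion $Z \to X$ of regular schemes has a push-forward, which satisfies the projection formula and commutes with smooth pull-backs, and $\Omega(Z) \to \Omega(X) \to \Omega(X \setminus Z) \to 0$ is exact.
\item It turns filtered limits with affine transition maps into colimits. In particular, restriction to a generic fiber is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
If $k=\mathbb{Q}$, let $K=k$ and let $\Psi$ be the identity of the stable motivic homotopy category $SH(k)$. If $k=\FF_p$, let $K=\mathbb{Q}_p$ and $\Psi=i^*j_* : SH(K) \to SH(k)$, where $i$ and $j$ are the inclusions of the closed and the generic point of $\Spec \ZZ_p$. This functor is exact and lax symmetric monoidal. By \cite{Spitzweck} and \cite[Section 4]{FS},
\begin{equation}\label{Splitting}
\Psi(H\ZZ) \cong H\ZZ \oplus \Sigma^{-1,-1}H\ZZ,
\end{equation}
with the unit in the first summand. (For $k=\mathbb{Q}$ the second summand is absent.)

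Let $f_c \MGL$ be the slice filtration of the cobordism spectrum over $K$. By the Hopkins-Morel theorem \cite[Section 8]{Hoyois}, its $c$-th slice is $\Sigma^{2c,c}H\ZZ \otimes \LL^{-c}$, compatibly with the map $\LL \to \MGL^{2*,*}(K)$. Since $\Sigma^{2c,c}SH^{\rm eff}(K)$ is a tensor ideal of $SH^{\rm eff}(K)$, the quotients $\MGL/f_c\MGL$ form a tower of commutative ring spectra. Put
$$\EE=\lim_c \Psi(\MGL/f_c\MGL).$$
As $\MGL$ is stable under base change, there is a ring map $\MGL_k \to \Psi(\MGL) \to \EE$. Thus $\EE$ is oriented, and $\Omega^b(X)=\EE^{2b,b}(X)$ is an oriented cohomology theory on smooth $k$-varieties \cite{Panin}.

By \eqref{Splitting}, the $c$-th layer of the tower contributes to $\EE^{a,b}(X)$ the groups
$$H^{a+2c,b+c}(X) \otimes \LL^{-c} \quad \text{and} \quad H^{a+2c-1,b+c-1}(X) \otimes \LL^{-c}.$$
Recall that $H^{a,b}(X)=0$ if $a>2b$, if $a>b+\dim X$, or if $b<0$. Hence the limit is attained at a finite stage in each bidegree, and $\EE^{a,b}(X)=0$ for $a>2b$. Together with the Gysin sequence, this gives (2) for smooth $k$-varieties.

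Because $k$ is perfect, every regular scheme that is quasi-projective over an extension of $k$ is a filtered limit of smooth $k$-varieties with flat affine transition maps. Projective morphisms, closed immersions and transversal squares descend to a finite stage. The groups $\EE^{a,b}$ are continuous, so the structures above pass to the limit and (3) holds. Finally, for a field $F$, the only layer that contributes in bidegree $(2b,b)$ is $c=-b$, and it contributes $\LL^b$. The only layer that contributes in bidegree $(2b-1,b)$ is the later one, $c=1-b$, and none contributes in bidegree $(2b+1,b)$. So no differential affects $\LL^b$, and $\LL \to \Omega(\Spec F)$ is an isomorphism.
\end{proof}

\section{Rational Classes on Quadrics}

In this section we attach to a form an ideal of $R_A$ and describe how it changes over the function field of a quadric.

Let $\varphi$ be a form of dimension $2r>0$ over $F$, let $X \subset \PP^{2r-1}$ be its quadric, and let $\bar X$ be its extension to an algebraically closed field. Let $h=c_1(\mathcal{O}(1))$, and let $l \in \Omega(\bar X)$ be the class of a chosen linear subspace $\PP^{r-1} \subset \bar X$. A split quadric is cellular, and $\Omega(\bar X)$ is a free $\LL$-module with basis
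$$1,h,\dots,h^{r-1},\ l,hl,\dots,h^{r-1}l$$
(see \cite{NZ}). It is the same over any field over which $\varphi$ is hyperbolic. The pairing $(x,y) \mapsto \deg(xy)$ on it is perfect, where $\deg$ is the push-forward to the point. A class in $\Omega(\bar X)$ is ``rational'' if it comes from $\Omega(X)$. The span $H$ of all the powers of $h$ consists of rational classes.

\begin{lem}\label{Basis}
The map $t^j \mapsto h^jl$ induces an isomorphism $R_\LL/(t^r) \cong \Omega(\bar X)/H$. Every linear subspace of $\bar X$ of dimension $j<r-1$ has class $h^{r-1-j}l$.
\end{lem}

\begin{proof}
Let $\iota$ be the embedding of $\bar X$ in $\PP^{2r-1}$. Then $\iota_*l=h^r$, so $h^r=\iota^*\iota_*l=[2](h)\,l$ on $\bar X$. Since also $h^rl=0$, the first statement follows. By the grading, the class of a subspace of dimension $j<r-1$ lies in the span of the $h^il$. The map $\iota_*$ is injective on this span, which gives the second statement.
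\end{proof}

For an $\LL$-algebra $A$, let $N_A(\varphi)$ be the cokernel of $\Omega(X) \otimes_\LL A \to \Omega(\bar X) \otimes_\LL A$. By Lemma \ref{Basis} it is a cyclic $R_A$-module, generated by $l$, on which $t$ acts as $h$. We denote its annihilator by $\rr_A(\varphi)$, so that
$$N_A(\varphi)=R_A/\rr_A(\varphi).$$
This ideal does not depend on the choice of $l$. It contains $t^r$, and it equals $R_A$ if $\varphi$ is hyperbolic. For an $A$-algebra $A'$ we have $\rr_{A'}(\varphi)=\rr_A(\varphi)R_{A'}$. By Proposition \ref{Cobordism}, the ideal does not change under purely transcendental extensions of $F$, and over a directed union of fields it is the union of the corresponding ideals.

\begin{lem}\label{Witt}
We have $\rr_A(\varphi \perp \HH)=\rr_A(\varphi)$. Consequently, if $\dim \varphi_{an}=2s$ then $t^s \in \rr_A(\varphi)$.
\end{lem}

\begin{proof}
We use Rost's decomposition of the isotropic quadric $\tilde X$ given by $\varphi(z)+xy=0$. Let $X^\circ$ be the complement of the rational point $z=y=0$. The divisor $\iota : Z \to X^\circ$ given by $y=0$ is a line bundle $p : Z \to X$, and its complement is an affine space. Hence $\Omega(X^\circ)$ is spanned by $1$ and $\iota_*p^*\Omega(X)$.

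Over the algebraic closure, $\Omega(\bar X^\circ)$ has basis $1,h,\dots,h^r,l,\dots,h^{r-1}l$. The map $\iota_*p^*$ is $\LL[h]$-linear and sends $1$ to $h$ and $l$ to $l$. So it identifies $\Omega(\bar X)$ with a complement of $\LL \cdot 1$. As the class of the removed point is rational, we get $N_A(\varphi) \cong N_A(\varphi \perp \HH)$.
\end{proof}

Let $\psi$ be a second form, of dimension $2s \geq 4$, with quadric $Y$. An element $\xi \in \Omega(Y \times X)$ acts as a correspondence $\xi_* : \Omega(\bar Y) \to \Omega(\bar X)$, and it takes rational classes to rational classes. It therefore induces maps
$$\xi_A : R_A \longrightarrow N_A(\psi) \longrightarrow N_A(\varphi),$$
compatible with change of $A$. They are $A$-linear, but need not commute with $t$.

\begin{prop}\label{Reduction}
The $A$-module $\rr_A(\varphi_{F(\psi)})/\rr_A(\varphi)$ is spanned by the elements $\xi_A(t^{s-1})$ with $\xi \in \Omega(Y \times X)$. In particular, if $t^{s-1} \in \rr_A(\psi)$ then $\rr_A(\varphi_{F(\psi)})=\rr_A(\varphi)$.
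\end{prop}

\begin{proof}
Every element of $\Omega(X_{F(\psi)})$ is the restriction of some $\xi$ to the generic fiber of $Y \times X \to Y$. Over an algebraic closure of $F(\psi)$, this restriction is $\xi_*[\eta]$, where $\eta$ is the point of $Y$ given by the generic point. By Lemma \ref{Basis}, $[\eta]=h^{s-1}l$.
\end{proof}

For Morava $K$-theory in characteristic $0$, the next statement is due to Sechin and Semenov \cite{SS}, and the use of the generic splitting tower follows Lavrenov and Sechin \cite{LS}.

\begin{cor}\label{Invisible}
If $A$ has height $N$ and $\psi \in I_q^{N+2}F$, then $N_A(\psi)=0$. Consequently, $\rr_A(\varphi_{F(\psi)})=\rr_A(\varphi)$ for every $\varphi$.
\end{cor}

\begin{proof}
By Nakayama's lemma, we may assume for the first statement that $A$ is a field, so that $t^{2^N}=0$ in $R_A$. By Theorem \ref{Holes}, each step in the generic splitting tower of $\psi$ is the function field of a form of dimension at least $2^{N+2}$. By Proposition \ref{Reduction}, such a step does not change $\rr_A(\psi)$. At the top of the tower $\psi$ is hyperbolic, so $\rr_A(\psi)=R_A$. The second statement follows from Proposition \ref{Reduction}.
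\end{proof}

\section{Sums of Generic Pfister Forms}

In this section we produce forms in $I_q^n$ whose ideals are arbitrarily small. Let $a,b_1,b_2,\dots$ be independent variables over $F$. Put $E_n=F(a,b_1,\dots,b_{n-1})$, $\pi_1=[1,a]$ and $\pi_n=\pi_{n-1} \perp b_{n-1}\pi_{n-1}$, and let $P_n$ be the quadric of $\pi_n$ over $E_n$. All the computations rest on one stratification.

\begin{rem}\label{Join}
Let $\varphi_1,\varphi_2$ be forms over a field $E$ with quadrics $X_1,X_2$. Let $b$ be a variable, and let $X$ be the quadric $\varphi_1(x)+b\varphi_2(y)=0$ over $E(b)$. It is the union of three smooth strata.
\begin{enumerate}
\item The closed subvariety $(X_1 \sqcup X_2)_{E(b)}$, where $y=0$ or $x=0$. We call its complement $X^\circ$.
\item The divisor $\iota : Z \to X^\circ$ where $\varphi_1(x)=\varphi_2(y)=0$. It is a $\mathbb{G}_m$-torsor $p : Z \to (X_1 \times X_2)_{E(b)}$. It is open in the $\PP^1$-bundle $J$ formed by the lines joining $X_1$ to $X_2$, and $J$ maps to $X$.
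\item The remaining open set. Here $b=-\varphi_1(x)/\varphi_2(y)$, so this is the generic fiber of a function on an open subset of a projective space over $E$.
\end{enumerate}
By Proposition \ref{Cobordism}, $\Omega(X)$ is spanned by the powers of $h$ and by push-forwards from $(X_1 \sqcup X_2)_{E(b)}$ and $J$.
\end{rem}

\begin{lem}\label{LH}
Let $f : W \to T$ be a smooth morphism of smooth varieties over a field. Suppose $S \subset \Omega(W)$ spans $\Omega(W_z)$ over $\LL$ for every point $z$ of the scheme $T$. Then $S$ spans $\Omega(W)$ over $\Omega(T)$.
\end{lem}

\begin{proof}
Let $G$ be the $\Omega(T)$-span of $S$ and let $x \in \Omega(W)$. Choose a maximal open set $U \subseteq T$, possibly empty, over which $x$ agrees with an element of $G$. We may assume that $x$ vanishes over $U$. If $U \neq T$, let $C$ be a nonempty regular irreducible open subset of $T \setminus U$. Over $U \cup C$, the class $x$ is the push-forward of some $y \in \Omega(f^{-1}C)$. By the hypothesis at the generic point of $C$, we can shrink $C$ so that $y$ is the restriction of an $\LL$-linear combination $g$ of elements of $S$. Then $x=f^*[C] \cdot g$ over $U \cup C$. The class $[C]$ extends to $T$, which contradicts the maximality of $U$.
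\end{proof}

We say that a smooth variety $V$ over a finitely generated purely transcendental extension of $F$ is ``K\"unneth'' if $\Omega(T) \otimes_\LL \Omega(V) \to \Omega(T \times_F V)$ is surjective for every smooth $F$-variety $T$. By Proposition \ref{Cobordism}, this property passes from $V$ to vector bundles and projective bundles over $V$, to open subsets and to generic fibers. Hence it passes to $\mathbb{G}_m$-torsors over $V$, and it survives adjoining a variable to the base field of $V$. It holds for $V$ if it holds for a smooth closed subvariety and its complement.

\begin{lem}\label{Kunneth}
For all $n \geq 1$ and $s \geq 0$, the quadric of $\pi_n \perp s\HH$ is K\"unneth.
\end{lem}

\begin{proof}
By the stratification in the proof of Lemma \ref{Witt}, it is enough to treat $s=0$. The scheme $P_1$ is the spectrum of a rational function field over $F$, so it is K\"unneth. Suppose $P=P_n$ is K\"unneth. By Remark \ref{Join}, the claim for $P_{n+1}$ will follow once $P \times P$ is K\"unneth, the product being taken over $E_n$.

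If $n=1$ then $P \times P=P \sqcup P$. Let $n \geq 2$. An isotropic Pfister form is hyperbolic, so every fiber of the first projection $P \times P \to P$ is a split quadric. Choose $\lambda \in \Omega(P \times P)$ that restricts to $l$ on the generic fiber. Its restriction to the fiber over any field-valued point $z$ is $\lambda_*[z]$, which is independent of $z$ by Lemma \ref{Basis}. So the classes $h^j$ and $h^j\lambda$, with $h$ taken from the second factor, span $\Omega$ of every fiber. By Lemma \ref{LH} they span $\Omega(T \times_F (P \times P))$ over $\Omega(T \times_F P)$. Since $P$ is K\"unneth, so is $P \times P$.
\end{proof}

In characteristic $0$, the next lemma can also be read off from Vishik and Yagita's computation of the cobordism of a Pfister quadric \cite{VY}.

\begin{lem}\label{Pfister}
If $n \geq 2$ and $A$ has height $n-1$, then $\rr_A(\pi_n) \subseteq \mm_AR_A$.
\end{lem}

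\begin{proof}
We may assume that $A$ is a field, so that $R_A=A[t]/(t^\nu)$ with $\nu=2^{n-1}$. We first show that $\deg$ vanishes on $\Omega(P_i) \otimes A$ for $i<n$. The push-forward of $h^j$ to $\PP^{2^i-1}$ is $h^j[2](h)$, which is zero because $2^i \leq \nu$. This settles $i=1$, where $\Omega(P_1)=\LL$. For $i>1$, the other generators given by Remark \ref{Join} come from projective varieties that map to $(P_{i-1})_{E_i}$. Their degrees vanish by induction, as $E_i/E_{i-1}$ is purely transcendental.

By the same remark, the rational classes in $\Omega(\bar P_n) \otimes A$ form a sum $H+G$, where $G$ consists of push-forwards of rational classes from projective varieties that map to $(P_{n-1})_{E_n}$. By the projection formula, $G$ is orthogonal to all rational classes.

Suppose $\rr_A(\pi_n) \neq 0$. Then this ideal contains $t^{\nu-1}$. Since $\dim \pi_n=2\nu$ and $\pi_n$ is hyperbolic over its own function field, Proposition \ref{Reduction} gives $\rr_A(\pi_n)=R_A$. So all classes are rational. The pairing is perfect, hence $G=0$ and $\Omega(\bar P_n) \otimes A=H$. This contradicts Lemma \ref{Basis}.
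\end{proof}

\begin{prop}\label{Product}
Let $\varphi$ be a form over $F$, let $b$ be a variable over $E_n$, and let $A$ have height $N$ for some $N$. Then over $E_n(b)$,
$$\rr_A(\varphi \perp b\pi_n) \subseteq \rr_A(\varphi)\,\rr_A(\pi_n).$$
\end{prop}

\begin{proof}
Apply Remark \ref{Join} over $E_n$ to $\varphi_1=\varphi \perp s\HH$ and $\varphi_2=\pi_n \perp s\HH$, and write $\dim \varphi_i=2r_i$. By Lemma \ref{Kunneth}, $\Omega(X^\circ)$ is spanned by the powers of $h$ and by the classes $\iota_*p^*(x_1 \times x_2)$ with $x_i \in \Omega(X_i)$. Over the algebraic closure, $x_i=f_i(h)+g_i(h)l$ with $g_i \in \rr_\LL(\varphi_i)$.

The hyperplane classes of $X$, $X_1$ and $X_2$ agree on $Z$. Let $L_1$ and $L_2$ be the maximal totally isotropic subspaces that define $l$ on $\bar X_1$ and $\bar X_2$, and define $l$ on $\bar X$ by $L_1 \oplus L_2$. Then $\iota_*p^*$ sends
$$1 \times 1 \mapsto [2](h), \qquad l \times 1 \mapsto h^{r_1}, \qquad 1 \times l \mapsto h^{r_2}, \qquad l \times l \mapsto l.$$
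Indeed, the first three are the classes of the transversal sections $\varphi_1(x)=0$, $x \in L_1$ and $y \in L_2$ of $\bar X^\circ$, and the last is the class of $\PP(L_1 \oplus L_2)$. Hence $\iota_*p^*(x_1 \times x_2) \equiv g_1(h)g_2(h)l$ modulo $H$.

The kernel of $\Omega(\bar X) \to \Omega(\bar X^\circ)$ is the image of $\Omega(\bar X_1) \oplus \Omega(\bar X_2)$. It is spanned over $\LL[h]$ by $h^{2r_2}$, $h^{r_2}l$, $h^{2r_1}$ and $h^{r_1}l$. Using Lemma \ref{Witt}, we obtain
$$\rr_A(\varphi \perp b\pi_n) \subseteq \rr_A(\varphi)\,\rr_A(\pi_n)+t^sR_A$$
for every $s$. The ring $R_A$ is noetherian and local, so Krull's intersection theorem completes the proof.
\end{proof}

\begin{cor}\label{Deep}
For any $n \geq 2$ and $M \geq 1$ there exist a purely transcendental extension $E/F$ and a form $\varphi \in I_q^nE$ such that $\rr_A(\varphi) \subseteq \mm_A^MR_A$ for every $A$ of height $n-1$ or $n$.
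\end{cor}

\begin{proof}
Start with $\HH$. Add $M$ forms $b\pi_n$ and then $M$ forms $b\pi_{n+1}$, each in new variables, and apply Proposition \ref{Product} and Lemma \ref{Pfister}.
\end{proof}

\section{Stable Forms}

In this section we show that the forms of Corollary \ref{Deep} keep a large anisotropic part throughout the towers we need. Fix $n \geq 2$ and $d \in D_n$, and put $\nu=2^{n-1}$. Consider well-ordered towers of fields, with unions at limit stages, in which each step is purely transcendental or is the function field of a form $\psi$ of one of two types:
\begin{enumerate}
\item[(a)] $\dim \psi>d$;
\item[(b)] $\psi \in I_q^{n+1}$ and $\dim \psi>2^{n+1}$.
\end{enumerate}
We call $\varphi \in I_q^nF$ ``$(n,d)$-stable'' if $\dim(\varphi_L)_{an} \geq d$ for every field $L$ reached from $F$ by such a tower. We call it ``strongly $(n,d)$-stable'' if this remains true when $\dim \psi=2^{n+1}$ is also allowed in (b).

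\begin{lem}\label{Nilpotent}
Let $A$ have height $n-1$. Suppose $[2](t)=\gamma t^\nu+\theta\varepsilon t^w$, where $\gamma,\theta$ are units of $A[[t]]$, $1 \leq w<\nu$, and $\varepsilon \in A$ is nilpotent of order $M$. Then $t \in R_A$ is nilpotent of order $w+M(\nu-w)$.
\end{lem}

\begin{proof}
In $R_A$ we have $t^\nu=\varepsilon t^w$ up to a unit. Put $c=w+M(\nu-w)$. Up to units, $t^c=\varepsilon^Mt^w=0$ and $t^{c-1}=\varepsilon^{M-1}t^{\nu-1}$. The latter is nonzero, because $t^{\nu-1}$ is part of a basis.
\end{proof}

Put
$$S_n=\{2^i+M(2^n-2^i) : 1 \leq i<n,\ M \geq 1\} \subseteq D_n.$$
This set contains every element of $D_n$ that is smaller than $2^{n+1}$ or divisible by $2^{n-1}$. In particular $S_2=D_2$.

\begin{prop}\label{Strong}
If $d \in S_n$, then every field has a purely transcendental extension with a strongly $(n,d)$-stable form.
\end{prop}

\begin{proof}
Write $d/2=w+M(\nu-w)$ with $w=2^{i-1}$. If $w=1$, let $A=\ZZ/2^M$ and $\varepsilon=2$. Otherwise let $A=\FF_2[\varepsilon]/(\varepsilon^M)$. Give $A$ a formal group law with $[2](t)=\varepsilon t^w \oplus t^\nu$. It has height $n-1$, and $t$ is nilpotent of order $d/2$ in $R_A$ by \eqref{Theta} and Lemma \ref{Nilpotent}.

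Corollary \ref{Deep} gives a form $\varphi \in I_q^n$ with $\rr_A(\varphi)=0$. This condition survives steps of type (a) by Proposition \ref{Reduction}, and all steps with $\psi \in I_q^{n+1}$ by Corollary \ref{Invisible}. Since $t^{d/2-1} \neq 0$, it implies $\dim \varphi_{an} \geq d$ by Lemma \ref{Witt}.
\end{proof}

For the remaining values of $d$ we use an obstruction of height $n$, and protect it by a condition of height $n-1$. The idea of carrying two conditions through the tower goes back to Izhboldin \cite{Izhboldin}, and it is also used by Karpenko \cite{Karpenko}. In both works the auxiliary condition is on the index of the Clifford algebra.

Assume $n \geq 3$, so that $\nu \geq 4$. Let $B=\ZZ_2[[v_1,v]]$, with maximal ideal $\mm$ and with a formal group law such that
$$[2](t)=2t \oplus v_1t^2 \oplus vt^\nu \oplus t^{2\nu}.$$
It has height $n$. The artinian rings
$$A_M=\big(B/(2^M,v_1)\big)[v^{-1}] \quad (M \geq 1), \qquad A'=\big(B/(2,v_1^2)\big)[v^{-1}]$$
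have height $n-1$. Put $e=2\nu-1$. By \eqref{Theta},
$$R_B/\big(v_1,\,v,\,[2](t)/t\big)=\ZZ_2[[t]]/(t^e+2\theta)$$
for a unit $\theta$. This is a discrete valuation ring with uniformizer $t$. For $x \in R_B$, let $\ord x$ be the valuation of its image. Thus $\ord t=1$, $\ord 2=e$, and all elements of $\mm R_B$ have order at least $e$.

The module $R_B$ is free over $B$, so each map $\xi_B : R_B \to R_B/\rr_B(\varphi)$ of Section 3 lifts to a $B$-linear map $\tilde\xi : R_B \to R_B$. If $A$ is a $B$-algebra with $\rr_A(\varphi)=0$, and $\rho_A : R_B \to R_A$ is the natural map, then
\begin{equation}\label{Compatible}
\rho_A \circ \tilde\xi=\xi_A \circ \rho_A.
\end{equation}
The next lemma is the main point of the proof. It makes no assumption on $\psi$.

\begin{lem}\label{Key}
Suppose $\rr_{A_2}(\varphi)=0$ and $\rr_{A'}(\varphi)=0$. Then for every $\psi$ and $\xi$ as in Section 3, every $j \geq 1$ and every $x \in t^jR_B$, we have $\ord \tilde\xi(x) \geq j$.
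\end{lem}

\begin{proof}
Write $\tilde\xi(t^j)=x_j+t^\nu y_j$, where $x_j,y_j \in B[t]$ have degree less than $\nu$. Let $\bar x_j,\bar y_j$ be their images in $\FF_2[t]/(t^\nu)$. Let $(C,\varepsilon,w)$ be either of the triples
$$\big(B/(4,v_1),\,2,\,1\big), \qquad \big(B/(2,v_1^2),\,v_1,\,2\big),$$
and let $A=C[v^{-1}]$, which is $A_2$ or $A'$. In both cases the annihilator of $\varepsilon$ in $C$ is $\varepsilon C$, and $v$ is not a zero divisor on $C$ or on $C/\varepsilon C$.

By \eqref{Theta}, over $A$ we have $[2](t)=\gamma t^\nu+\theta\varepsilon t^w$ with $\gamma \equiv v$ and $\theta \equiv 1$ modulo $t^\nu$. So $t^\nu \in \varepsilon R_A$, and it follows that
$$\varepsilon t^\nu=0, \qquad t^{2\nu}=0, \qquad vt^\nu+\varepsilon t^w=0 \qquad \text{in } R_A.$$
Multiply the last relation by $t^i$, where $i \geq 0$, and apply $\xi_A$. By \eqref{Compatible} and the same relations,
$$v\,x_{i+\nu}-\varepsilon t^wy_{i+\nu}+\varepsilon x_{i+w}=0$$
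in $R_A$. Since $\varepsilon t^\nu=0$ and $1,\dots,t^{\nu-1}$ is a basis of $R_A$, this equation also holds in $A[t]/(t^\nu)$, and hence in $C[t]/(t^\nu)$. Reducing it modulo $\varepsilon$ shows that $x_{i+\nu}=\varepsilon z$ for some $z$. Then $vz-t^wy_{i+\nu}+x_{i+w}$ is killed by $\varepsilon$, so it is a multiple of $\varepsilon$. Reducing modulo $(\varepsilon,v)$ for each of the two triples, we get
$$\bar x_{i+1}=t\,\bar y_{i+\nu}, \qquad \bar x_{i+2}=t^2\,\bar y_{i+\nu} \qquad \text{for all } i \geq 0.$$
Thus $\bar x_1 \in (t)$ and $\bar x_{i+2}=t\bar x_{i+1}$, so $\bar x_j \in (t^j)$ for all $j \geq 1$. In particular $\bar x_j=0$ for $j \geq \nu$. The first equation then gives $\bar y_{i+\nu} \in (t^i)$ for $0 \leq i<\nu$. Altogether,
$$\tilde\xi(t^j) \in t^jR_B+\mm R_B \qquad \text{for } 1 \leq j \leq e.$$

For $j \leq e$, the ideal $t^jR_B$ lies in $Bt^j+\dots+Bt^e+\mm R_B$, so the lemma holds for these $j$. For $j>e$, the relation $[2](t)=0$ gives
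$$t^jR_B \subseteq 2t^{j-e}R_B+(v_1,v)R_B.$$
Since $\tilde\xi$ is $B$-linear and $\ord 2=e$, the lemma follows by induction on $j$.
\end{proof}

\begin{lem}\label{Kernel}
Every element of the kernel of $\rho_{A_M} : R_B \to R_{A_M}$ has order at least $M(\nu-1)$.
\end{lem}

\begin{proof}
Put $c=M(\nu-1)$. By \eqref{Theta}, the ring $Q=R_B/(v_1,[2](t)/t)$ equals $\ZZ_2[[v,t]]/(\gamma t^{\nu-1}+2\theta)$ for some $\gamma$ and some unit $\theta$. So $Q$ is a regular local ring with parameters $t$ and $v$, and $2^M \in t^cQ$. Therefore $Q/t^cQ$ embeds in $(Q/t^cQ)[v^{-1}]$, and the map from $R_B$ to the latter ring factors through $R_{A_M}$. Hence the kernel of $\rho_{A_M}$ maps into $t^cQ$. The order is computed in $Q/vQ$, which gives the claim.
\end{proof}

\begin{thm}\label{Stable}
For every $n \geq 2$ and $d \in D_n$, every field has a purely transcendental extension with an $(n,d)$-stable form.
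\end{thm}

\begin{proof}
By Proposition \ref{Strong} we may assume that $n \geq 3$ and $d=2c$ with $c \geq 2\nu$. Put $M=\lfloor (c-1)/(\nu-1) \rfloor$, so that $M \geq 2$. Consider the following conditions on a form $\varphi$:
\begin{enumerate}
\item[(i)] $\rr_{A_M}(\varphi)=0$ and $\rr_{A'}(\varphi)=0$;
\item[(ii)] every element of $\rr_B(\varphi)$ has order at least $c$.
\end{enumerate}
By Corollary \ref{Deep}, applied with a large exponent, some $\varphi \in I_q^n$ satisfies both over a purely transcendental extension. By Lemma \ref{Witt}, (ii) implies $\dim \varphi_{an} \geq d$. Both conditions survive purely transcendental extensions and directed unions. It remains to show that they pass to the function field of a form $\psi$ of dimension $2s$ and of type (a) or (b).

We begin with (i). By Lemma \ref{Nilpotent}, $t$ is nilpotent of order $1+M(\nu-1) \leq c$ in $R_{A_M}$, and of order $2\nu-2 \leq c$ in $R_{A'}$. In type (a) we have $s-1 \geq c$, so Proposition \ref{Reduction} applies. In type (b), Corollary \ref{Invisible} applies.

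For (ii), it is enough by Proposition \ref{Reduction} to show that $\ord \tilde\xi(t^{s-1}) \geq c$ for every $\xi$. In type (a) this follows from Lemma \ref{Key}, which applies because $A_2$ is a quotient of $A_M$. In type (b) we have $N_{A_M}(\psi)=0$ by Corollary \ref{Invisible}. So $\xi_{A_M}=0$, and by \eqref{Compatible} the image of $\tilde\xi$ lies in the kernel of $\rho_{A_M}$. Moreover $s-1 \geq 2\nu$, so $t^{s-1} \in \mm R_B$. By Lemma \ref{Kernel},
$$\ord \tilde\xi(t^{s-1}) \geq e+M(\nu-1) \geq (2\nu-1)+(c-\nu+1)>c. \qedhere$$
\end{proof}

\section{The Values of $u^n(F)$}

In this section we construct the fields and compare the outcome with earlier results.

\begin{thm}\label{Main}
Let $F_0$ be any field, let $m \geq 2$, and let each of $d_2,\dots,d_m$ be a positive integer or $\infty$. There is an extension $F/F_0$ with $u^n(F)=d_n$ for $2 \leq n \leq m$ if and only if
$$d_2 \geq d_3 \geq \dots \geq d_m \qquad \text{and} \qquad d_n \in D_n \cup \{\infty\} \ \text{ for all } n.$$
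In this case $F$ can be chosen with $u^1(F)=d_2$. If $d_m \in S_m \cup \{\infty\}$, one can also require $I_q^{m+1}F=0$.
\end{thm}

\begin{proof}
The conditions are necessary by Theorem \ref{Holes}. Assume they hold, and put $d_1=d_2$. Stability is preserved by purely transcendental extensions. So by Theorem \ref{Stable} and Proposition \ref{Strong}, there is an extension $F_1/F_0$ that carries an $(n,d)$-stable form $\varphi_{n,d}$ for every $2 \leq n \leq m$ and every $d \in D_n$, with $\varphi_{n,d}$ strongly stable when $d \in S_n$.

Call a form $\psi$ ``large'' if $\psi \in I_q^j$ and $\dim \psi>d_j$ for some $1 \leq j \leq m$. Given $F_i$, well-order the isometry classes of large forms over $F_i$, pass to their function fields one after another, and let $F_{i+1}$ be the union. Put $F=\bigcup_i F_i$. A large form over $F$ comes from a large form over some $F_i$, so it is isotropic. Hence $u^j(F) \leq d_j$ for $1 \leq j \leq m$.

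Now fix $2 \leq n \leq m$ and $d \in D_n$ with $d \leq d_n$, and consider a form $\psi \in I_q^j$ with $\dim \psi>d_j$. If $j \leq n$, then $\dim \psi>d_n \geq d$, so $\psi$ is of type (a). If $j>n$, then $\psi \in I_q^{n+1}$ and $\dim \psi>d_j \geq 2^{n+1}$, so $\psi$ is of type (b). Therefore the anisotropic part of $\varphi_{n,d}$ over $F$ has dimension at least $d$. This proves $u^n(F)=d_n$, and then also $u^1(F)=d_2$.

If $d_m \in S_m \cup \{\infty\}$, count the $(m+1)$-fold Pfister forms as large too. Then $I_q^{m+1}F=0$. For $n<m$ the new steps are of type (b). For $n=m$ we use only the strongly stable forms $\varphi_{m,d}$ with $d \in S_m$ and $d \leq d_m$, and these suffice to give $u^m(F)=d_m$.
\end{proof}

\begin{cor}\label{Values}
For every $n \geq 2$, the set of values of $u^n$ on the fields of any given characteristic is $D_n \cup \{0,\infty\}$. For every $d \in D_n$ there is a field $F$ of characteristic $2$ with $u(F)=u^2(F)=\dots=u^n(F)=d$.
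\end{cor}

\begin{proof}
An algebraically closed field has $u^n=0$. For the other values, apply Theorem \ref{Main} to a constant sequence.
\end{proof}

Under Kato's isomorphism, symbols in $H_2^n(F)$ correspond to $n$-fold Pfister forms. Thus $sl_2^n(F)$ is the least $s$ such that every element of $I_q^nF$ is congruent modulo $I_q^{n+1}F$ to a sum of $s$ such forms.

\begin{cor}\label{Length}
If $\operatorname{char}(F_0)=2$, the fields constructed in Theorem \ref{Main} satisfy $sl_2^n(F) \geq \lfloor d_n/2^n \rfloor$ for $2 \leq n \leq m$. In particular, for every $m \geq 3$ there is a field of characteristic $2$ with $sl_2^2(F)=\dots=sl_2^{m-1}(F)=\infty$, $sl_2^m(F)=1$ and $H_2^{m+1}(F)=0$.
\end{cor}

\begin{proof}
Let $d \leq d_n$ be a positive multiple of $2^n$. Then $d \in S_n$, so $\varphi_{n,d}$ is strongly stable. Suppose that over $F$ it is congruent modulo $I_q^{n+1}F$ to a sum of $s$ Pfister forms of dimension $2^n$. The generic splitting tower of the difference consists of function fields of forms in $I_q^{n+1}$ of dimension at least $2^{n+1}$. At its top, the anisotropic part of $\varphi_{n,d}$ has dimension at least $d$ and at most $2^ns$. Hence $s \geq d/2^n$.

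For the last statement, take $d_2=\dots=d_{m-1}=\infty$ and $d_m=2^m$. An anisotropic form of dimension $2^m$ in $I_q^mF$ is similar to a Pfister form (see \cite{EKM}), so $sl_2^m(F)=1$.
\end{proof}

\begin{rem}
Theorem \ref{Main} describes all tuples $(u^2(F),\dots,u^m(F))$ with nonzero entries. It leaves one question about the full sequence open. If $u^m(F) \neq 0$ and $u^{m+1}(F)=0$, we do not know whether $u^m(F)$ can be an arbitrary element of $D_m$. We have shown this only for the elements of $S_m$.
\end{rem}

When $m=2$ we have $S_2=D_2$, and Theorem \ref{Main} gives fields with $I_q^3F=0$ and any even value $u^2(F) \geq 4$. These values are the ones obtained in \cite{Merkurjev} and \cite{MTW}. The ring $A$ of Proposition \ref{Strong} then has height $1$, which is the height of $K$-theory, and the ideal $\rr_A(\varphi)$ plays the part of the index of the Clifford algebra.

When $n \geq 3$ and the characteristic is not $2$, passing from Merkurjev's fields to iterated Laurent series in $n-2$ variables gives the values of $u^n$ that are divisible by $2^{n-1}$. For $n=3$ these are $8,12,16,20,\dots$, whereas Corollary \ref{Values} gives every even number from $8$ on except $10$. The odd values of the classical $u$-invariant, studied in \cite{Izhboldin}, \cite{Vishik} and \cite{Karpenko}, concern odd-dimensional forms and are not treated here.

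Finally, the product bound for $sl_2^n(F)$ in \cite[Section 3]{CM} assumes $2^n \leq u^n(F) \leq u^2(F)<\infty$. Theorem \ref{Main} lists exactly the tuples $(u^2(F),\dots,u^n(F))$ to which it applies. By \cite[Section 4]{CM}, the condition $sl_2^n(F)=1$ implies $sl_2^{n+1}(F) \leq 1$. Corollary \ref{Length} shows that it gives no bound in the degrees $2,\dots,n-1$.

\end{document}
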